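\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, dsfont}
\usepackage[hmarginratio=1:1]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathds{1}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sS}{\mathsf{S}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\let\phi\varphi
\let\epsilon\varepsilon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The disc is not asymptotically optimal]{The disc is not asymptotically optimal\\ for high Dirichlet eigenvalues}
\author{Claude}
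\date{Autonomous unpublished manuscript}

\begin{abstract}
The two-term Weyl formula suggests that, among planar sets of given area, the disc minimizes the $n$-th Dirichlet eigenvalue up to an error $o(\sqrt n)$, and that the minimizers approach the disc. We prove that the first statement is false: for every large $n$ there is a smooth star-shaped domain whose $n$-th eigenvalue lies below that of the disc by $c\sqrt n$. We also prove that the minimizers do not converge to the disc in $C^1$.
\end{abstract}

\maketitle

\section{Introduction and main results}

For an open set $\Omega\subset\R^2$ of finite measure, let $\lambda_1(\Omega)\leq\lambda_2(\Omega)\leq\ldots$ be the eigenvalues of the Dirichlet Laplacian $-\Delta_\Omega$, and let $N(\Omega,\lambda)=\#\{n:\lambda_n(\Omega)<\lambda\}$. If $\Omega$ is bounded and smooth and its periodic billiard trajectories have measure zero, then by Ivrii's theorem~\cite{Iv}
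\begin{equation}\label{eq:weyl}
N(\Omega,\lambda)=\frac{|\Omega|}{4\pi}\lambda-\frac{\Haus^1(\partial\Omega)}{4\pi}\sqrt\lambda+o(\sqrt\lambda)\quad\mbox{as }\lambda\to\infty\,.
\end{equation}
For the disc $D$ of unit area this goes back to Kuznetsov and Fedosov~\cite{KF}, and it reads
\begin{equation}\label{eq:disc}
N(D,\lambda)=\frac{\lambda}{4\pi}-\frac{\sqrt\lambda}{2\sqrt\pi}+o(\sqrt\lambda)\,,\qquad \lambda_n(D)=4\pi n+4\pi\sqrt n+o(\sqrt n)\,.
\end{equation}

One of the main reasons for studying the error in~\eqref{eq:weyl} is the problem
\begin{equation*}
\lambda_n^*=\inf\{\lambda_n(\Omega):|\Omega|=1\}\,,
\end{equation*}
which has minimizers among quasi-open sets~\cite{Bu,MP}. Formula~\eqref{eq:weyl} and the isoperimetric inequality suggest that $\lambda_n^*=\lambda_n(D)+o(\sqrt n)$ and that the minimizers tend to $D$. This line of thought was initiated by Antunes and Freitas~\cite{AF}, who confirmed its analogue for rectangles. Bucur and Freitas~\cite{BF} proved convergence to the disc under a perimeter constraint. Frank and Larson proved two-term asymptotics for Riesz means of every positive order on Lipschitz domains~\cite{FL2}, and showed that for these means the disc is optimal to second order among planar convex sets~\cite{FL3}. The first-order statement $\lambda_n^*\sim4\pi n$ is equivalent to P\'olya's conjecture~\cite{CE}, which Tang and Wang~\cite{TW} have recently proved for simply connected domains.

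\subsection{Main results}
In~\cite{FL1} Frank and Larson added small teeth to a square to show that the error in the two-term formula can decay arbitrarily slowly. We show that, for the counting function, teeth adapted to the wavelength produce an error of the same order as the second term. The gain exceeds the cost in perimeter.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there is a $c>0$ such that the following holds for all sufficiently large $\lambda$. There is a domain $\Omega=\{re^{i\theta}:0\leq r<\varrho(\theta)\}$ of unit area, with $\varrho$ smooth and $\|\varrho-\pi^{-1/2}\|_{C^1}\leq\epsilon$, such that
\begin{equation*}
N(\Omega,\lambda)\geq\frac{\lambda}{4\pi}-\Bigl(\frac1{2\sqrt\pi}-c\Bigr)\sqrt\lambda\,.
\end{equation*}
\end{theorem}

Our second result says that such a gain is impossible without a definite excess of perimeter.

\begin{theorem}\label{thm:rigid}
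Let $\Omega_j$ be Jordan domains of unit area with $\Haus^1(\partial\Omega_j)\to2\sqrt\pi$, and let $\Lambda_j\to\infty$. Then
\begin{equation*}
N(\Omega_j,\Lambda_j)\leq\frac{\Lambda_j}{4\pi}-\frac{\sqrt{\Lambda_j}}{2\sqrt\pi}+o(\sqrt{\Lambda_j})\,.
\end{equation*}
\end{theorem}

\begin{corollary}\label{cor:min}
There is a $c>0$ such that for all sufficiently large $n$
\begin{equation*}
\lambda_n^*\leq\lambda_n(D)-c\sqrt n\,,
\end{equation*}
and every Jordan domain $\Omega$ of unit area with $\lambda_n(\Omega)\leq\lambda_n^*+c\sqrt n$ satisfies
\begin{equation*}
\Haus^1(\partial\Omega)\geq\Haus^1(\partial D)+c\,.
\end{equation*}
In particular, no subsequence of minimizers for $\lambda_n^*$ converges to a disc in $C^1$. The same holds with $\lambda_n^*$ replaced by the infimum over Jordan domains.
\end{corollary}

\subsection{Additional remarks}
It is classical that a set of periodic trajectories of positive measure creates eigenvalue clusters of the size of the second Weyl term~\cite{SV}. No Euclidean table with such a set is expected to exist. The known examples of large remainders~\cite{LT,EPT} use smaller families of trajectories and have errors $o(\sqrt\lambda)$.

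We get around this by letting the table depend on $\lambda$. Two opposite arcs of a circle, of length about $\delta$, are replaced by Fresnel mirrors whose facets are pieces of circles centred at the antipodal point. As in Rowland's mounting in optics, the inscribed angle theorem then produces a $4$-periodic trajectory for every pair of facets. The length of this trajectory is twice the \emph{product} of the radii of the two facets. If the radii form a suitable arithmetic progression, all these trajectories resonate at the same frequency. The gain is of order $\delta^2\sqrt\lambda$, and we shall bound the cost by $O(\delta^{9/4}\sqrt\lambda)$.

The construction is two-dimensional, and we do not know whether Theorem~\ref{thm:main} holds in higher dimensions. Our results also leave open whether the minimizers converge to a disc in measure or in the Hausdorff distance.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:outline}

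Here we give the construction and derive the theorem from three propositions, which are proved in Sections~\ref{sec:layer}--\ref{sec:beams}. There is a small parameter $\delta$ and a large parameter $k$, and we set
\begin{equation*}
h=\sqrt{\pi/k}\,,\qquad\beta=\delta^{1/6}\,,\qquad\alpha=\delta/\beta\,.
\end{equation*}
We always let $k\to\infty$ first. Unless stated otherwise, implicit constants do not depend on $\delta$ or $k$, and $o(1)$ refers to $k\to\infty$ with $\delta$ fixed. We write $B_r$ for the disc of radius $r$ about the origin, $B=B_1$, $D_1=-i\partial_1$, and $\|\cdot\|_1$, $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms.

\subsection{Geometric construction}
Fix an even $\zeta\in C_0^\infty(-1,1)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $[-\frac12,\frac12]$. Let $\Sigma$ be a smooth non-decreasing function with
\begin{equation*}
\Sigma(r+1)=\Sigma(r)+1\,,\qquad\Sigma(r)=0\ \mbox{ for }|r|\leq\tfrac{1-\beta}2\,,\qquad|\Sigma^{(j)}|\leq C_j\beta^{-j}\ \mbox{ for }j\geq1\,.
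\end{equation*}
In the polar coordinates $x=(0,-1)+R(\sin\vartheta,\cos\vartheta)$ the unit circle is $R=2\cos\vartheta$, and its point $(\sin a,\cos a)$ has $\vartheta=a/2$. Replace the arc $|\vartheta|\leq\delta$ by the curve
\begin{equation*}
R=2\cos\vartheta+f(\vartheta)\,,\qquad f(\vartheta)=\zeta(\vartheta/\delta)\bigl(h\Sigma(2h^{-1}\cos\vartheta)-2\cos\vartheta\bigr)\,,
\end{equation*}
and replace the opposite arc by the mirror image of this curve in the $x_1$-axis. Call the resulting smooth domain $\Omega_k$. For large $k$,
\begin{equation}\label{eq:f}
|f|\leq h\,,\qquad|f'|\lesssim\alpha\,,\qquad|f''|\lesssim\alpha^2/h\,,\qquad|f^{(j)}|\leq C_{\delta,j}h^{1-j}\,.
\end{equation}
Where $|\vartheta|\leq\delta/2$ and $|2h^{-1}\cos\vartheta-i|\leq\frac{1-\beta}2$ for an integer $i$, the boundary is an arc of the circle $R=ih$. These arcs and their mirror images are the \emph{facets}.

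We need one more parameter. Let $w$ be a smooth function, bounded together with its derivatives, which vanishes for $|x_1|\leq\sin\delta$ and is positive otherwise. For real $|t|\leq k^{1/4}$ put
\begin{equation*}
\Phi_t(x)=\Bigl(\int_0^{x_1}\bigl(1-tw(y)^2/k\bigr)^{-1/2}dy,\ x_2\Bigr)\,,\qquad\Omega_{k,t}=\Phi_t(\Omega_k)\,.
\end{equation*}
The map $\Phi_t$ fixes the \emph{strip} $\{|x_1|\leq\sin\delta\}$ and differs from the identity by $o(h)$ in $C^\infty(B_2)$. By~\eqref{eq:f} the following hold for large $k$, uniformly in $t$.
\begin{enumerate}
\item[(G1)] $B_{1-2h}\subset\Omega_{k,t}\subset B_{1+2h}$, and $\partial\Omega_{k,t}$ is a polar graph about the origin with slope $O(\alpha)$.
\item[(G2)] Every boundary point has interior and exterior tangent discs of radius $ch/\alpha^2$. At distance more than $C\delta$ from $(0,\pm1)$ this radius can be replaced by $h^{1/2}$.
\item[(G3)] $\Haus^1(\partial\Omega_{k,t})=2\pi+O(\delta\alpha^2)+o(1)$.
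\end{enumerate}
For (G3), expand the length element in $f$ and $f'$. The term linear in $f'$ contributes $O(h)$ after an integration by parts.

Set $H_t=-\Delta_{\Omega_{k,t}}$ and $A_t=\sqrt{H_t}-k$. We shall average over $t$ with the probability measure $dp_k(t)$ proportional to
\begin{equation*}
\1(|t|\leq k^{1/8})\,\frac{dt}{t^2+T^2}\,,\qquad T=k^{1/16}\,.
\end{equation*}

\subsection{The contribution of the boundary}
Let $\chi(x)=\chi_1(|x|)\chi_2(|x_2|)$, where $0\leq\chi_i\leq1$. Here $\chi_1$ passes from $1$ to $0$ on $[1-2\delta^4,1-\delta^4]$ and $\chi_2$ does so on $[1-2\delta^2,1-\delta^2]$. Each is a rescaled copy of a fixed smooth function.

\begin{proposition}\label{prop:layer}
Uniformly in $|t|\leq k^{1/4}$, for large $k$,
\begin{equation}\label{eq:remainder}
\Bigl|N(\Omega_{k,t},\kappa^2)-\frac{\kappa^2}{4\pi}|\Omega_{k,t}|\Bigr|\lesssim k\quad\mbox{for }k/2\leq\kappa\leq2k\,.
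\end{equation}
Moreover, if $\kappa=k+O(1)$, then
\begin{equation}\label{eq:layer}
\Tr\bigl((1-\chi)\1(H_t<\kappa^2)\bigr)=\frac{\kappa^2}{4\pi}\int_{\Omega_{k,t}}(1-\chi)\,dx-k\Bigl(\frac12+O(\delta^{9/4})+o(1)\Bigr)\,.
\end{equation}
\end{proposition}

\subsection{The contribution of the interior}
We use the standard semiclassical calculus with Planck constant $1/k$; see~\cite[Chapters 4, 5 and 9]{Zw}. For $q\in C_0^\infty(B\times\R^2)$ let $\Op(q)$ be the Weyl quantization of $q$, multiplied on both sides by a cut-off in $C_0^\infty(B)$ which equals one near the $x$-support of $q$.

By~\eqref{eq:remainder}, $A_t$ has $O(k)$ eigenvalues in each unit interval contained in $[-k/2,k/2]$. Together with $N(\Omega_{k,t},\lambda)\lesssim\lambda$ this gives $\Tr(1+|A_t|)^{-3}\lesssim k$, with tails that are uniformly small after division by $k$. By G\aa rding's inequality and a diagonal argument, every sequence $k\to\infty$ has a subsequence along which
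\begin{equation}\label{eq:mu}
k^{-1}\int\Tr\bigl(\Op(q)g(A_t)\bigr)\,dp_k(t)\to\int q(x,\omega)g(s)\,d\mu(x,\omega,s)
\end{equation}
for all $q$ and all continuous $g$ with $|g(s)|\lesssim(1+|s|)^{-3}$. Here $\mu$ is a positive measure on $B\times\R^2\times\R$. Since $(k^{-2}H_t-1)g(A_t)=O(1/k)$ for compactly supported $g$, the measure $\mu$ is carried by $|\omega|=1$, and~\eqref{eq:mu} remains true with $\Op(q)$ replaced by multiplication by $\chi$.

Since $\Tr([H_t,\Op(q)]g(A_t))=0$, the measure $\mu$ is invariant under motion along straight lines in $B$. Hence $d\mu=d\tau\,dm(\ell,s)$, where $\ell$ runs over the oriented chords of $B$ and $\tau$ is arc length on $\ell$. We write Liouville measure in the same way as $dx\,d\omega=d\tau\,d\ell$.

Suppose that $g$ is a Schwartz function and $\supp\hat g\subset(-d,d)$, where $d$ is the distance from the $x$-support of $q$ to $\partial B$. By finite propagation speed, applied to the even function $g(\sigma-k)+g(-\sigma-k)$ of $\sigma=\sqrt{H_t}$, we may replace $H_t$ in~\eqref{eq:mu} by the Laplacian on $\R^2$. Thus
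\begin{equation}\label{eq:short}
\int qg\,d\mu=(2\pi)^{-2}\int q\,dx\,d\omega\int g\,ds\,.
\end{equation}
In particular, on the set of chords which meet $B_{1/2}$,
\begin{equation}\label{eq:short2}
\int_{s\in\R}g(s)\,dm(\ell,s)=(2\pi)^{-2}\Bigl(\int g\,ds\Bigr)d\ell\qquad\mbox{if }\supp\hat g\subset(-\tfrac12,\tfrac12)\,.
\end{equation}

The averaging in $t$ removes all oscillations coming from chords that leave the strip.

\begin{proposition}\label{prop:average}
On the set of chords not contained in the strip, $dm=(2\pi)^{-2}d\ell\,ds$.
\end{proposition}

A chord contained in the strip either has both ends near the same pole, and then $\chi$ vanishes on it, or it belongs to the set $\cS$ of chords with endpoints
\begin{equation}\label{eq:ends}
(\sin a,\cos a)\quad\mbox{and}\quad(\sin b,-\cos b)\,,\qquad|a|,|b|\leq\delta\,.
\end{equation}
For each of the two orientations $d\ell=\frac12\cos\frac{a+b}2\,da\,db$, so $\cS$ has measure $4\delta^2(1+O(\delta^2))$. Put $\nu_\delta=m(\cS\times\cdot\,)$. By~\eqref{eq:short2}, $\nu_\delta$ gives mass $O(\delta^2)$ to every unit interval.

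\begin{proposition}\label{prop:island}
However the subsequences are chosen, $\delta^{-2}\nu_\delta$ converges vaguely as $\delta\to0$ to the measure $\nu_0$ defined by
\begin{equation*}
\int g\,d\nu_0=\frac1{4\pi}\sum_{n\in\Z}\int_{-1/2}^{1/2}\int_{-1/2}^{1/2}g\Bigl(\frac\pi4\bigl(n+\tfrac12+uv\bigr)\Bigr)\,du\,dv\,.
\end{equation*}
\end{proposition}

\subsection{Conclusion of the proof}
Let $s_0=3\pi/16$ and $\kappa=k+s_0$. Fix an even real Schwartz function $\rho$ with $\int\rho=1$ and $\supp\hat\rho\subset(-\frac12,\frac12)$, and set
\begin{equation*}
\Psi_\eta(s)=\1(s<s_0)-\int_{-\infty}^{\eta(s_0-s)}\rho(r)\,dr\,.
\end{equation*}
This function is lower semicontinuous, decays rapidly and has integral zero. Take $\eta=\delta^4$. Finite propagation speed, applied to the second term of $\Psi_\eta$, gives
\begin{equation*}
\Tr\bigl(\chi\1(H_t<\kappa^2)\bigr)=\frac{\kappa^2}{4\pi}\int\chi\,dx+\Tr\bigl(\chi\Psi_\eta(A_t)\bigr)+o(k)\,.
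\end{equation*}
Let
\begin{equation*}
E(k)=k^{-1}\int\Bigl(N(\Omega_{k,t},\kappa^2)-\frac{\kappa^2}{4\pi}|\Omega_{k,t}|\Bigr)dp_k(t)\,,
\end{equation*}
and construct $\mu$ from a sequence along which $E(k)$ tends to its lower limit. By~\eqref{eq:layer} and~\eqref{eq:mu},
\begin{equation*}
\liminf_{k\to\infty}E(k)\geq-\frac12-C\delta^{9/4}+\int\chi\Psi_\eta\,d\mu\,.
\end{equation*}
By Proposition~\ref{prop:average} only the chords in $\cS$ contribute to the last integral. On these, \eqref{eq:short2} allows us to replace $\Psi_\eta$ by $\Psi_1$, and $\int_\ell\chi\,d\tau=2+O(\delta^2)$. Hence
\begin{equation*}
\int\chi\Psi_\eta\,d\mu=2\int\Psi_1\,d\nu_\delta+O(\delta^4)\,.
\end{equation*}
The measure $\nu_0$ has no atoms, so $\delta^{-2}\int\Psi_1\,d\nu_\delta\to\int\Psi_1\,d\nu_0$. By Poisson summation,
\begin{equation*}
\sum_{n\in\Z}\Psi_1\bigl(x+\tfrac\pi4n\bigr)=\tfrac12-\bigl\{\tfrac4\pi(s_0-x)\bigr\}\,,
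\end{equation*}
where $\{\cdot\}$ is the fractional part. For $x=\frac\pi4(\frac12+uv)$ the right side equals $\frac14+uv$. Therefore $\int\Psi_1\,d\nu_0=1/(16\pi)$, and for every sufficiently small $\delta$
\begin{equation*}
\liminf_{k\to\infty}E(k)>-\frac12+\frac{\delta^2}{9\pi}\,.
\end{equation*}
Fix such a $\delta$, so small that the slope in (G1) is much less than $\epsilon$. For each large $k$ there is then a $t$ with
\begin{equation}\label{eq:gain}
N(\Omega_{k,t},\kappa^2)\geq\frac{\kappa^2}{4\pi}|\Omega_{k,t}|-\Bigl(\frac12-\frac{\delta^2}{9\pi}\Bigr)k\,.
\end{equation}

It remains to adjust the area. Given a large $\lambda$, define $k$ by $\kappa^2(\pi+20h)=\lambda$, and choose $t$ as in~\eqref{eq:gain}. By (G1), $0\leq\pi+20h-|\Omega_{k,t}|\leq40h$. Add to the polar graph of $\partial\Omega_{k,t}$ the function $\sigma k^{-1/5}\zeta(k^{1/5}\theta)$, with $\sigma\geq0$ chosen so that the new domain has area $\pi+20h$. Then $\sigma=O(k^{-1/10})$, so the change is $o(1)$ in $C^1$.

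The $r$-neighbourhood of the boundary of the added region $G$ has area $O(rk^{-1/5})$ for $r\leq k^{-1/5}$. Courant's argument, that is, Dirichlet bracketing with dyadic squares, therefore gives $N(G,\kappa^2)\geq\kappa^2|G|/4\pi-O(k^{4/5}\log k)$. By bracketing once more, the new domain satisfies~\eqref{eq:gain} up to an error $o(k)$. Rescaling it to unit area proves Theorem~\ref{thm:main}, subject to the three propositions.\qed

\section{An estimate near the boundary}\label{sec:layer}

Let $e_\Omega(x,\kappa)$ be the diagonal of the kernel of $\1(-\Delta_\Omega<\kappa^2)$. Comparison with the free heat kernel gives $0\leq e_\Omega\lesssim\kappa^2$. The next lemma rests on Seeley's observation~\cite{Se} that it is enough for a ray to be free in \emph{one} of the two time directions.

\begin{lemma}\label{lem:local}
Suppose that $B(x_0,\rho)\subset D'\subset\Omega$, where $D'$ is a disc of radius $R$, and that $\kappa\rho\geq1$. Let $\psi\in C_0^\infty(B(x_0,\rho/4))$ be real, with derivatives of order $j\leq8$ bounded by $C\rho^{-j}$. Then
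\begin{equation*}
\Bigl|\int\psi(x)\Bigl(e_\Omega(x,\kappa)-\frac{\kappa^2}{4\pi}\Bigr)dx\Bigr|\lesssim\kappa\rho\Bigl((\rho/R)^{3/4}+(\kappa\rho)^{-1/2}\Bigr)\,.
\end{equation*}
\end{lemma}

\begin{proof}
We may take $x_0=0$ and $\rho=1$. Writing $\psi$ as a difference of squares, we may also assume $\psi=\phi^2$ with $\phi\in C_0^\infty(B_{1/2})$. Let $\psi_\xi=e^{i\xi\cdot x}\phi$, and let $\mu_\xi$ and $\mu_\xi^0$ be the spectral measures of $\psi_\xi$ for $-\Delta_\Omega$ and for $-\Delta_{\R^2}$. The quantity to be estimated is
\begin{equation*}
(2\pi)^{-2}\int_{\R^2}(\mu_\xi-\mu_\xi^0)\bigl([0,\kappa^2)\bigr)\,d\xi\,.
\end{equation*}
We have $\|(-\Delta-|\xi|^2)^2\psi_\xi\|\lesssim(1+|\xi|)^2$. By Chebyshev's inequality the integrand is $O((\kappa+|\xi|)^{-4})$ outside the annulus $\kappa/2\leq|\xi|\leq2\kappa$. This part contributes $O(1)$.

Let $r=\min\{\frac{R-1}2,\kappa^{2/3}\}$ and let $e$ be a unit vector pointing towards the centre of $D'$. Then $B(re,r+1)\subset D'$. If $|\omega|=1$ and $\omega\cdot e\geq0$, it follows that
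\begin{equation}\label{eq:tube}
B(\tau\omega,\tfrac12)\subset\Omega\quad\mbox{for }0\leq\tau\leq\max\bigl\{2r\,\omega\cdot e,\ (r+\tfrac14)^{1/2}\bigr\}\,.
\end{equation}
Put $\theta=(1+r)^{-1/4}$. Split the annulus into $\Gamma_1$, where $|\xi\cdot e|\leq\theta|\xi|$, and the rest $\Gamma_2$. Put
\begin{equation*}
t_1=\frac{(1+r)^{1/2}}{16\kappa}\,,\qquad t_2=\frac{(1+r)^{3/4}}{16\kappa}\,,
\end{equation*}
so that $t_i\lesssim\kappa^{-1/2}$. The function
\begin{equation*}
u(t,x)=e^{i\xi\cdot x-it|\xi|^2}\sum_{j=0}^3\frac{(it)^j}{j!}(\Delta^j\phi)(x-2t\xi)
\end{equation*}
satisfies $u(0)=\psi_\xi$ and $\|(i\partial_t+\Delta)u\|\lesssim|t|^3$. If $\xi\in\Gamma_i$, then by~\eqref{eq:tube} it is supported in $\Omega$ either for $0\leq t\leq t_i$ or for $-t_i\leq t\leq0$. On that interval Duhamel's formula, applied to both operators, gives $|\hat\mu_\xi(t)-\hat\mu_\xi^0(t)|\lesssim t^4$. As the measures are real, the same bound holds for all $|t|\leq t_i$.

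Let $M_i=\int_{\Gamma_i}\mu_\xi\,d\xi$ and $M_i^0=\int_{\Gamma_i}\mu_\xi^0\,d\xi$. These measures have equal mass. The density of $M_i^0$ at $\sigma^2$ is
\begin{equation*}
\frac12\int|\hat\phi(\xi')|^2\,\Haus^1\bigl(\{\omega\in\mathbb S^1:\sigma\omega-\xi'\in\Gamma_i\}\bigr)\,d\xi'\,.
\end{equation*}
It is $O(1)$ for $i=2$. For $i=1$ the angular measure is $O(\theta+|\xi'|/\kappa)$, so the density is $O(\theta)$. Esseen's smoothing inequality~\cite[Section XVI.3]{Fe} states that
\begin{equation*}
\sup_\lambda\bigl|(M_i-M_i^0)([0,\lambda))\bigr|\lesssim\int_{-t_i}^{t_i}\frac{|\hat M_i(t)-\hat M_i^0(t)|}{|t|}\,dt+\frac1{t_i}\Bigl\|\frac{dM_i^0}{d\lambda}\Bigr\|_\infty\,.
\end{equation*}
The first term is $O(\kappa^2t_i^4)=O(1)$. For both $i$ the second is $O(\kappa(1+r)^{-3/4})$, and $(1+r)^{-3/4}\lesssim R^{-3/4}+\kappa^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:layer}]
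Write $\Omega=\Omega_{k,t}$ and $d(x)=\dist(x,\partial\Omega)$. For a large constant $M$ let $\psi_M=\zeta(kd/M)$. By~\eqref{eq:f} and (G2), for large $k$ the derivatives of $\psi_M$ of order $j$ are $O((k/M)^j)$.

\emph{The layer $d\leq M/k$.} Let $x$ satisfy $\kappa d(x)=y$, with $y$ bounded. By (G2), the domain $\kappa(\Omega-x)$ lies between a disc and the complement of a disc, which are tangent to each other and have radii tending to infinity. By domain monotonicity its heat kernel at the origin converges to that of a half-plane. By the continuity theorem for Laplace transforms,
\begin{equation*}
\kappa^{-2}e_\Omega(x,\kappa)\to\frac1{4\pi}\Bigl(1-\frac{J_1(2y)}y\Bigr)\,.
\end{equation*}
We have $\int_0^\infty J_1(2y)y^{-1}dy=1$, and the integrand is $O(y^{-3/2})$. Integrating in normal coordinates and using (G3), we find for $\kappa=k+O(1)$ that
\begin{equation}\label{eq:wavelength}
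\int_\Omega\psi_M\Bigl(e_\Omega-\frac{\kappa^2}{4\pi}\Bigr)dx=-k\Bigl(\frac12+O(\delta\alpha^2)+O(M^{-1/2})+o(1)\Bigr)\,.
\end{equation}

\emph{The remaining region.} Take a Whitney partition of unity $\sum_j\phi_j=1$ on $\Omega$, with $\phi_j$ supported in $B(x_j,d_j/8)$, where $d_j=d(x_j)$. Along a part of the boundary of length $l\geq\rho$ there are $O(l/\rho)$ indices with $\rho\leq d_j\leq2\rho$. We apply Lemma~\ref{lem:local} with $\rho=d_j/2$ to each non-zero function $\phi_j(1-\psi_M)(1-\chi)$. The derivative bounds hold with absolute constants, since $d_j\lesssim\delta^4$ where $\chi_1$ varies and $d_j\lesssim\delta^2$ where $\chi_2$ varies.

All these indices have $d_j\gtrsim M/k$, so the terms $\kappa\rho(\kappa\rho)^{-1/2}$ add up to $O(kM^{-1/2})$. For the terms $\kappa\rho(\rho/R)^{3/4}$ there are three cases.
\begin{itemize}
\item If $d_j\geq8h$, take $D'=B_{1-2h}$. Either $d_j\lesssim\delta^4$, or $d_j\lesssim\delta^2$ and $x_j$ is within $O(\delta)$ of a pole. These terms add up to $O(k\delta^3+k\delta^{5/2})$.
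\item If $d_j<8h$ and $x_j$ is within $O(\delta)$ of a pole, take the tangent disc of radius $ch/\alpha^2$. These terms add up to $O(k\delta\alpha^{3/2})=O(k\delta^{9/4})$.
\item For the other indices with $d_j<8h$, take the tangent disc of radius $h^{1/2}$. These terms add up to $o(k)$.
\end{itemize}
Adding~\eqref{eq:wavelength} and letting $M\to\infty$ after $k\to\infty$ gives~\eqref{eq:layer}. For~\eqref{eq:remainder}, fix $M$, use $e_\Omega\lesssim\kappa^2$ on $\supp\psi_M$, and repeat the summation without the factor $1-\chi$.
\end{proof}

\section{Averaging over the deformation}\label{sec:average}

We have no description of how waves that leave the strip behave when they return to the Fresnel mirrors. Instead we use that $H_t$ is essentially linear and monotone in $t$, so that averaging amounts to making $t$ imaginary. This is the mechanism of spectral averaging~\cite{SW}. A stretching parameter was used for a different purpose by Hassell~\cite{Ha}.

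\begin{proof}[Proof of Proposition~\ref{prop:average}]
Fix $z$ with $\im z>0$. In this proof constants may depend on $z$, $\delta$ and the test symbol. The unitary change of variables defined by $\Phi_t$ turns $H_t$ into
\begin{equation*}
H_0-\frac tkD_1w^2D_1+V_t\quad\mbox{in }L^2(\Omega_k)\,,
\end{equation*}
where $V_t$ is a function with $\|V_t\|_\infty\lesssim|t|/k$. It changes $\Op(q)$ by $o(1)$ in norm. Define, in the sense of forms on $H^1_0(\Omega_k)$,
\begin{equation*}
Y=\frac{wD_1}{\sqrt2\,k}\,,\qquad K_t=\frac{H_0-k^2}{2k}-tY^*Y\,,\qquad R_t=(K_t-z)^{-1}\,,
\end{equation*}
now for complex $t$ with $\im t\geq0$ and $|t|\leq k^{1/4}$. We have
\begin{equation*}
-\im\langle u,(K_t-z)u\rangle=\im z\,\|u\|^2+\im t\,\|Yu\|^2\,.
\end{equation*}
Hence $R_t$ exists, is analytic in $t$, and satisfies
\begin{equation}\label{eq:Rnorm}
\|R_t\|\lesssim1\,,\qquad\|YR_t\|\lesssim\min\{1,(\im t)^{-1/2}\}\,.
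\end{equation}
The first bound in the minimum follows from the real part of the same form.

For real $t$, \eqref{eq:remainder} gives $\|R_t\|_2\lesssim\sqrt k$. For complex $t$ we have $\re(K_t+k)\gtrsim(H_0+k^2)/k$, so that $\|(K_t+k)^{-1}\|_2\lesssim k\|(H_0+k^2)^{-1}\|_2\lesssim1$. By the resolvent identity, $\|R_t\|_2\lesssim k$. The function $\log\|R_t\|_2$ is subharmonic in the half-disc of radius $k^{1/4}$. Seen from a point with $|t|\leq k^{1/8}$, the circular part of its boundary has harmonic measure $O(k^{-1/8})$. Therefore
\begin{equation}\label{eq:RHS}
\|R_t\|_2\lesssim\sqrt k\quad\mbox{for }|t|\leq k^{1/8}\,,\ \im t\geq0\,.
\end{equation}

Let $q$ be real and supported where $w(x_1)\xi_1\neq0$. Then $\Op(q)=XY+O(1/k)$, where $X=\Op(\sqrt2\,q/(w\xi_1))$ is bounded. The analytic function
\begin{equation*}
F(t)=k^{-1}\Tr(XYR_t^3)
\end{equation*}
satisfies $|F(t)|\lesssim k^{-1}\|YR_t\|\|R_t\|_2^2$. By~\eqref{eq:Rnorm} and~\eqref{eq:RHS} it is bounded in the half-disc of radius $k^{1/8}$, and $|F(iT)|\lesssim T^{-1/2}$. The residue theorem gives
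\begin{equation*}
\int F\,dp_k=F(iT)+O(Tk^{-1/8})\to0\,.
\end{equation*}
For real $t$, on the other hand, the resolvent identity and~\eqref{eq:RHS} show that
\begin{equation*}
F(t)=k^{-1}\Tr\Bigl(\Op(q)\bigl(A_t+\tfrac1{2k}A_t^2-z\bigr)^{-3}\Bigr)+o(1)\,.
\end{equation*}
By~\eqref{eq:mu} we conclude that $\int q\,(s-z)^{-3}d\mu=0$ for all $z$ with $\im z>0$.

Let $\mu_q$ be the real measure on $\R$ obtained by integrating $q$ against $\mu$ in $(x,\omega)$. Its total variation on unit intervals is uniformly bounded. We have shown that the second derivative of its regularized Stieltjes transform vanishes. Thus $\mu_q$ has an affine density, which must be constant, and~\eqref{eq:short} identifies the constant as $(2\pi)^{-2}\int q\,dx\,d\omega$.

Every non-vertical chord which is not contained in the strip passes through the open set where $w(x_1)\omega_1\neq0$. The vertical chords form a $\mu$-null set, by~\eqref{eq:short} with $g\geq0$. The proposition follows from the invariance of $\mu$.
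\end{proof}

\section{Quasimodes between the mirrors}\label{sec:beams}

In this section we prove Proposition~\ref{prop:island}, using Gaussian beams; see~\cite{Ra} for background. Fix $s_*\in\R$ and a small $\epsilon>0$. Error terms $O(\delta)$ may depend on $s_*$.

Let $\cS^+$ be the set of upward chords in $\cS$. For $\ell\in\cS^+$ with endpoints~\eqref{eq:ends} write
\begin{equation*}
2\cos\frac a2=(i+u)h\,,\qquad2\cos\frac b2=(j+v)h\,,\qquad i,j\in\Z\,,\quad u,v\in[-\tfrac12,\tfrac12)\,.
\end{equation*}
We call $\ell$ \emph{good} if $\delta^2\leq|a|,|b|\leq\delta-\delta^2$ and $|u|,|v|\leq\frac12-\beta$. As $k\to\infty$ the pair $(u,v)$ becomes equidistributed with respect to $d\ell$. In particular the good chords make up a fraction $1-O(\beta)$ of $\cS^+$.

If $\ell$ crosses the $x_1$-axis at $y_0$ with direction $(\eta,\sqrt{1-\eta^2})$, then $d\ell=dy_0\,d\eta$. The coherent states
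\begin{equation*}
v_\ell(x_1)=(k/\pi)^{1/4}e^{ik\eta x_1-k(x_1-y_0)^2/2}
\end{equation*}
satisfy $\frac k{2\pi}\int_{\R^2}|v_\ell\rangle\langle v_\ell|\,dy_0\,d\eta=1$. Define an isometry $\mathcal E\colon L^2(\R)\to L^2(\R^2)$ by
\begin{equation*}
(\mathcal Ev)(x)=\1(|x_2|\leq\tfrac12)\Bigl(\exp\bigl(ix_2((k+s_*)^2-D_1^2)_+^{1/2}\bigr)v\Bigr)(x_1)\,.
\end{equation*}

\begin{lemma}\label{lem:quasi}
Let $\ell$ be good, and suppose that $s=\frac\pi4(n+\frac12+uv)$ with $n\in\Z$ satisfies $|s-s_*|\leq\epsilon$. Then there is a $U\in C^\infty(\overline{\Omega_k})$, supported in the interior of the strip and vanishing on $\partial\Omega_k$, such that uniformly in $\ell$
\begin{gather*}
\|U\|^2=8+O(\delta)+o(1)\,,\qquad k^{-1}\|(-\Delta-(k+s)^2)U\|\leq O(\delta)+o(1)\,,\\
|\langle\mathcal Ev_\ell,U\rangle|\geq1-C\epsilon-O(\delta)-o(1)\,.
\end{gather*}
\end{lemma}

\begin{proof}
\emph{Step 1. The periodic trajectory.} Let $a_0,b_0$ have the signs of $a,b$ and satisfy $2\cos\frac{a_0}2=ih$ and $2\cos\frac{b_0}2=jh$. The points
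\begin{align*}
P_1&=(\sin b_0,-\cos b_0)\,,&P_2&=(\sin a_0,\cos a_0)\,,\\
P_3&=(-\sin b_0,-\cos b_0)\,,&P_4&=(-\sin a_0,\cos a_0)
\end{align*}
lie both on $\partial B$ and on facets. The normal at $P_2$ and at $P_4$ passes through $(0,-1)$, which is the midpoint of the arc $P_1P_3$. The normal at $P_1$ and at $P_3$ passes through $(0,1)$, the midpoint of the arc $P_2P_4$. By the inscribed angle theorem, $P_1P_2P_3P_4$ is a periodic billiard trajectory.

Put $\sC=\cos\frac{a_0}2\cos\frac{b_0}2$ and $\sS=\sin\frac{a_0}2\sin\frac{b_0}2$. The legs $P_mP_{m+1}$ have lengths
\begin{equation*}
L_1=L_3=2(\sC-\sS)\,,\qquad L_2=L_4=2(\sC+\sS)\,.
\end{equation*}
The total length is $L=8\sC=2h^2ij=8+O(\delta^2)$. By the choice of $h$,
\begin{equation}\label{eq:resonance}
kL=2\pi ij\in2\pi\Z\,.
\end{equation}
At $P_2$ the facet has radius $2\cos\frac{a_0}2$ and the angle of incidence is $|b_0|/2$. Thus at $P_2$, and likewise at the other vertices, the radius times the cosine of the angle of incidence equals $2\sC$. We also note that
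\begin{equation}\label{eq:confocal}
\frac1{L_1}+\frac1{L_2}-\frac1\sC=\frac{\sS^2}{\sC(\sC^2-\sS^2)}=O(a_0^2b_0^2)\,.
\end{equation}

On the $m$-th leg we use Cartesian coordinates $(\tau,y)$ with origin $P_m$ and $\tau$ along the leg, and we put $Y=\sqrt k\,y$. We orient the $y$-axes so that $y$ is preserved to first order at each reflection, with $y$ increasing to the right on the first leg. In the coordinates of the first leg, $\ell$ is the line $Y=Y_1+(Y_2-Y_1)\tau/L_1$. Differentiating $2\cos\frac a2$ and $2\cos\frac b2$ gives
\begin{equation}\label{eq:uv}
\begin{aligned}
u&=-\pi^{-1/2}\sin\tfrac{a_0}2\;Y_2\,(1+O(\delta^2))+o(1)\,,\\
v&=-\pi^{-1/2}\sin\tfrac{b_0}2\;Y_1\,(1+O(\delta^2))+o(1)\,.
\end{aligned}
\end{equation}
In particular $|Y_2|\lesssim1/|a_0|$ and $|Y_1|\lesssim1/|b_0|$. In the same way, the facet through $P_2$ covers the interval $|Y\sin\frac{a_0}2|\leq\sqrt\pi\,(\frac{1-\beta}2-C\delta^2)$, and similarly for the other facets.

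\emph{Step 2. The profiles.} A \emph{beam} on a leg is a function $k^{1/4}e^{i(k+s)\tau}W(\tau,Y)$. Applying $-\frac1{2k}(-\Delta-(k+s)^2)$ to it replaces $W$ by
\begin{equation}\label{eq:paraxial}
\bigl(i\partial_\tau+\tfrac12\partial_Y^2\bigr)W+\tfrac1{2k}\bigl(2is\,\partial_\tau W+\partial_\tau^2W\bigr)\,.
\end{equation}
The propagator of the leading part factors as
\begin{equation}\label{eq:fresnel}
e^{il\partial_Y^2/2}=e^{-i\pi/4}M_l\mathcal F_lM_l\,,\qquad M_l=e^{iY^2/2l}\,,
\end{equation}
where $\mathcal F_l$ is the unitary operator with kernel $(2\pi l)^{-1/2}e^{-iYY'/l}$.

Let $F(\tau,Y)$ be the Gaussian solution of $(i\partial_\tau+\frac12\partial_Y^2)F=0$ which is centred on $\ell$ and which, where $\ell$ crosses the $x_1$-axis, is a translate of $\pi^{-1/4}e^{-Y^2/2}$ times a linear phase. Define
\begin{equation*}
G_1=M_{L_1}F(0,\cdot)\,,\qquad G_{m+1}=-e^{-i\pi/4}e^{i(k+s)L_m}\mathcal F_{L_m}G_m\quad(m=1,\ldots,4)\,.
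\end{equation*}
Then $G_1(Y)=e^{iY_2Y/L_1}\gamma(Y-Y_1)$, where $\gamma$ belongs to a fixed compact family of centred complex Gaussians. With $r=L_1/L_2$ we have $(\mathcal F_{L_2}\mathcal F_{L_1}G)(Y)=r^{1/2}G(-rY)$. Hence $G_1,\ldots,G_4$ are Gaussians of width comparable to one, centred at $Y_1$, $Y_2$, $-Y_1/r$ and $-rY_2$. By~\eqref{eq:resonance},
\begin{equation*}
G_5(Y)=-e^{isL}\,r\,G_1(r^2Y)\,.
\end{equation*}
Now $r^2-1=-4\sS(1+O(\delta^2))$ and $|\sS|(1+|Y_1|+|Y_2|)\lesssim\delta$. Therefore, in $L^2$,
\begin{equation*}
r\,G_1(r^2\,\cdot)=e^{i(r^2-1)Y_1Y_2/L_1}G_1+O(\delta)=e^{-2\pi iuv}G_1+O(\delta)+o(1)\,,
\end{equation*}
where the second equality uses~\eqref{eq:uv}. Since $sL=2\pi(n+\frac12+uv)+O(\delta^2)$, we arrive at
\begin{equation}\label{eq:closure}
\|G_5-G_1\|\leq O(\delta)+o(1)\,.
\end{equation}

\emph{Step 3. The reflections.} Since $\ell$ is good, the centre of $G_m$ is at distance at least $c\beta/\delta$ from the ends of the interval covered by the facet through $P_m$. Let $\zeta_m$ be a smooth cut-off supported inside this interval and equal to one within distance $c\beta/2\delta$ of the centre. Put $K_m=\zeta_mM_{L_m}^{-1}G_m$ for $m=1,\ldots,4$. Multiplication by $\zeta_m$ changes the Gaussian by $O(\delta)$ in $L^2$.

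Let $(\tilde\tau,\tilde y)$ be the coordinates of the leg arriving at $P_m$, shifted so that $P_m$ is the origin. Define $\tilde K_m$ by requiring that
\begin{equation}\label{eq:bc}
e^{i(k+s)\tilde\tau}\tilde K_m(\sqrt k\,\tilde y)+e^{i(k+s)\tau}K_m(\sqrt k\,y)=0\quad\mbox{on the facet}\,,
\end{equation}
and extend it by zero. On the facet, $\tilde y=y+O(y^2)$ and $\tau-\tilde\tau=y^2/(2\sC)+O(y^3)$ by Step 1. Thus
\begin{equation*}
\tilde K_m=-e^{iY^2/2\sC}K_m+o(1)\quad\mbox{in }C_0^\infty(\R)\,.
\end{equation*}
By~\eqref{eq:confocal} and the bounds on $Y_1,Y_2$, multiplication by $e^{iY^2/2\sC}M_{L_1}^{-1}M_{L_2}^{-1}$ changes each $G_m$ by $O(\delta^2)$. Combining this with~\eqref{eq:fresnel} and~\eqref{eq:closure}, we obtain, with indices modulo $4$,
\begin{equation}\label{eq:match}
\bigl\|e^{i(k+s)L_m}e^{iL_m\partial_Y^2/2}K_m-\tilde K_{m+1}\bigr\|\leq O(\delta)+o(1)\,.
\end{equation}

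\emph{Step 4. The quasimode.} Let $\theta_k$ be smooth, with $\theta_k(\tau)=0$ for $\tau\leq k^{-1/4}$ and $\theta_k(\tau)=\tau$ for $\tau\geq2k^{-1/4}$, and with $\theta_k'=O(1)$, $\theta_k''=O(k^{1/4})$. On the $m$-th leg take the beam with
\begin{equation*}
W=\zeta(k^{-1/6}Y)\Bigl[\zeta(\tau)\,e^{i\theta_k(\tau)\partial_Y^2/2}K_m+(1-\zeta(\tau))\,e^{-i(k+s)L_m}e^{-i\theta_k(L_m-\tau)\partial_Y^2/2}\tilde K_{m+1}\Bigr]\,,
\end{equation*}
continued at both ends up to the boundary. Let $U$ be the sum of the four beams.

Within distance $k^{-1/4}$ of its ends a beam is supported in a tube that meets $\partial\Omega_k$ only in the facet, because there the boundary is a graph of slope $O(\alpha)$ over the $y$-axis. Elsewhere the beam is supported in $|y|\leq k^{-1/3}$ and stays away from the boundary, by (G1). Thus $U$ vanishes on $\partial\Omega_k$ by~\eqref{eq:bc}, and it is supported in the interior of the strip.

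For fixed $\delta$ the profiles are bounded in the Schwartz space. Hence the cut-off in $Y$, the modification of $\tau$ near the ends, and the second term of~\eqref{eq:paraxial} all contribute $o(1)$ to the $L^2$ norm of~\eqref{eq:paraxial}. The derivative of $\zeta(\tau)$ contributes $O(\delta)+o(1)$, by~\eqref{eq:match}. This proves the second claim. The four legs lie on distinct lines, since $|a|,|b|\geq\delta^2$, so the beams are orthogonal up to $o(1)$. This proves the first claim.

Finally, expand the square root in the definition of $\mathcal E$ to second order about $k\eta$, and use that $\eta=O(\delta)$. Up to a constant phase and an $L^2$ error $O(\delta^2)+o(1)$, the function $\mathcal Ev_\ell$ equals $k^{1/4}e^{i(k+s_*)\tau}F(\tau,Y)$ on $\{|x_2|\leq\frac12\}$. There the first beam has $W=F+O(\delta)+o(1)$, and the other three are asymptotically orthogonal to $\mathcal Ev_\ell$. As $|s-s_*|\leq\epsilon$, the third claim follows.
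\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:island}]
Let $G\in C_0^\infty(s_*-\epsilon,s_*+\epsilon)$ be real. Let $Z$ be the compact set of points $(x,\omega)$ with $|x_2|\leq\frac12$ on chords in $\cS^+$. Choose a symbol $0\leq q\leq1$ equal to one near $Z$, and put $X=\Op(q)$. For good $\ell$ we have $\|(X-1)\mathcal Ev_\ell\|=o(1)$.

The function $U$ of Lemma~\ref{lem:quasi} lies in the domain of $H_t$ for every $t$, because $\Phi_t$ fixes the strip. It satisfies $\|(A_t-s)U\|\leq O(\delta)+o(1)$. Hence
\begin{equation*}
\|G(A_t)X\mathcal Ev_\ell\|^2\geq\frac{|\langle X\mathcal Ev_\ell,G(A_t)U\rangle|^2}{\|U\|^2}\geq\frac{1-C\epsilon}8\sum_{n\in\Z}G\bigl(\tfrac\pi4(n+\tfrac12+uv)\bigr)^2-C_G\delta-o(1)\,.
\end{equation*}
Here at most one term of the sum is non-zero, and if there is none the final bound is trivial. Since $\mathcal E$ is an isometry,
\begin{equation*}
\Tr\bigl(XX^*G(A_t)^2\bigr)\geq\frac k{2\pi}\int_{\ell\text{ good}}\|G(A_t)X\mathcal Ev_\ell\|^2\,d\ell\,.
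\end{equation*}
We average over $t$, let $k\to\infty$, and then shrink the support of $q$ to $Z$. The chords in $\cS^+$ have total measure $2\delta^2(1+O(\delta^2))$, and each spends a length $1+O(\delta^2)$ in $\{|x_2|\leq\frac12\}$. By symmetry in $x_2$, the downward chords give the same contribution. Using the equidistribution of $(u,v)$ we obtain
\begin{equation*}
\liminf_{\delta\to0}\delta^{-2}\int G^2\,d\nu_\delta\geq(1-C\epsilon)\int G^2\,d\nu_0\,.
\end{equation*}

Let $\nu_*$ be any vague limit point of $\delta^{-2}\nu_\delta$. A partition of unity in $s$, followed by $\epsilon\to0$, shows that $\nu_*\geq\nu_0$. If $g$ is a Schwartz function with $\supp\hat g\subset(-\frac12,\frac12)$, then $\int g\,d\nu_*=\pi^{-2}\int g$ by~\eqref{eq:short2}, and $\int g\,d\nu_0=\pi^{-2}\int g$ by Poisson summation. Taking $g>0$ shows that $\nu_*=\nu_0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:rigid} and Corollary~\ref{cor:min}}

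This section uses the boundary transport of Tang and Wang~\cite{TW}. Identify $\R^2$ with $\mathbb C$, and let $\Omega=F(B)$ with $F$ univalent near $\overline B$. Let $\gamma\colon[0,2\pi]\to\partial\Omega$ be a positively oriented parametrization, and let $S$ be the unilateral shift on $\ell^2(\mathbb N_0)$. Define unitary operators by
\begin{equation*}
W'(\theta)=-\frac{ik}2\bigl(\gamma'(\theta)S^*+\overline{\gamma'(\theta)}S\bigr)W(\theta)\,,\qquad W(0)=1\,,\qquad V=W(2\pi)\,.
\end{equation*}
The following is proved in~\cite[Sections 3--5]{TW}. There is a continuous family of unitary operators $U_r$, $0\leq r\leq1$, real analytic for $r>0$, with $U_0=1$, with $U_r-1$ trace class, and with $U_1$ unitarily equivalent to $V^*$, such that:
\begin{enumerate}
\item[(a)] $L_r=-iU_r^*\partial_rU_r\geq0$ and $\int_0^1\Tr L_r\,dr=k^2|\Omega|/2$.
\item[(b)] If $k^2$ is a Dirichlet eigenvalue of $F(B_{r_*})$ of multiplicity $m$, then at least $m$ eigenphases of $U_r$ tend to $2\pi$ from below as $r\uparrow r_*$.
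\end{enumerate}

We need these facts with a remainder term; see also Baur's exact formula~\cite{Ba}. By analytic perturbation theory the eigenphases in $(0,2\pi)$ form analytic branches. By (a) these are non-decreasing and start from $0$, and their total increase is at most $k^2|\Omega|/2$. In particular only finitely many of them exceed $\pi$. By (b) and domain monotonicity, at least $N(\Omega,k^2)$ branches reach $2\pi$ at radii $r_*<1$. The branches present at $r=1$ end at the eigenphases $\phi_j\in(0,2\pi)$ of $V^*$. Hence
\begin{equation}\label{eq:TW}
N(\Omega,k^2)\leq\frac{k^2|\Omega|}{4\pi}-\frac1{2\pi}\sum_j\phi_j\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Rescale the domains to area $\pi$ and write the energy as $k^2$. Replace each domain by $F(B_r)$, where $F$ is its Riemann map and $r$ is close to one. This leaves the counting function unchanged, does not increase the length of the boundary, and decreases the area by as little as we please. By~\eqref{eq:TW} it then suffices to show that
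\begin{equation}\label{eq:goal}
\liminf k^{-1}\sum_j\phi_j\geq\pi
\end{equation}
along any sequence of analytic Jordan curves with length tending to $2\pi$ and area tending to $\pi$, with $k\to\infty$.

Parametrize with constant speed, and write $\gamma=\sum c_ne^{in\theta}$. As in Hurwitz's proof of the isoperimetric inequality, $\sum(n^2-n)|c_n|^2\to0$. So after a rotation $\gamma'=e^{i\theta}(1+\epsilon(\theta))$, where $\epsilon$ is bounded and tends to $0$ in $L^2$. Let $\mathbf n$ be the number operator on $\ell^2(\mathbb N_0)$. Then $\tilde W(\theta)=e^{i\theta\mathbf n}W(\theta)$ solves
\begin{equation*}
\tilde W'=ik\bigl(J-\re(\bar\epsilon S)\bigr)\tilde W\,,\qquad J=\mathbf n/k-\re S\,.
\end{equation*}
Extending $\epsilon$ periodically, we have $\tilde W(2\pi m)=V^m$.

We use the semiclassical calculus on the circle, in which $S$ and $\mathbf n/k$ have the symbols $e^{i\phi}$ and $p$. For symbols compactly supported in $\{p>0\}$ we have $\Tr\Op(q)=\frac k{2\pi}\int q\,d\phi\,dp+o(k)$. The symbol of $J$ is $E=p-\cos\phi$. For $|E|<1$ its level set in $\{p\geq0\}$ is the arc $|\phi|\leq\phi_E=\arccos(-E)$. Let $\mathcal Z$ be the region $\{|E|<1,\ p\geq0\}$ with the two ends of each arc identified. It has area $2\pi$. Let $\mathcal T_\theta$ be the flow on $\mathcal Z$ given by $\dot\phi=-1$, $\dot E=0$. Its period is $2\phi_E$, so for each $m\neq0$ the fixed points of $\mathcal T_{2\pi m}$ form a null set.

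Let $q$ be real and supported in $\{|E|<1,\ p>0\}$, and put $Q=\Op(q)$ and $\rho(\theta)=\tilde WQQ^*\tilde W^*$. We claim that the semiclassical measure of $\rho(\theta)$ is transported by $\mathcal T_\theta$. The argument is a simple instance of that in~\cite{GL}. We test with the operators
\begin{equation*}
X=\Op(b)\,,\quad b\in C_0^\infty(\{p>0\})\,,\qquad\mbox{and}\qquad X=\zeta(\mathbf n/k)J^l\,,\quad l\geq0\,,
\end{equation*}
the latter with symbol $b=\zeta(p)E^l$. Since $[S,S^*]$ has rank one, $\|[X,S]\|_1+\|[X,S^*]\|_1=O(1)$ in both cases. Thus
\begin{equation*}
\frac d{d\theta}\,k^{-1}\Tr(X\rho)=k^{-1}\Tr\bigl(ik[X,J]\rho\bigr)+O(|\epsilon(\theta)|)\,.
\end{equation*}
In both cases the commutator is supported away from $p=0$, and $ik[X,J]=\Op(\dot b)+O(1)$ in trace norm, where $\dot b=(-\partial_\phi+\sin\phi\,\partial_p)b$ is the derivative of $b$ along the flow.

As $\rho(\theta)$ is bounded, along a subsequence $k^{-1}\Tr(X\rho(\theta))\to\frac1{2\pi}\int bf_\theta$ for all $\theta$. Here $f_\theta$ is a uniformly bounded density, $f_0=q^2$, and
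\begin{equation}\label{eq:transport}
\frac d{d\theta}\int bf_\theta=\int\dot b\,f_\theta\,.
\end{equation}
By polynomial approximation this also holds for $b=\zeta(p)G(E)$ with $G$ smooth. Any $b\in C_0^\infty(\mathcal Z)$ is the sum of such a function and one that vanishes at $p=0$. Cutting off the latter in $\{p\leq\eta\}$ changes both sides of the integrated form of~\eqref{eq:transport} by $O(\eta)$, because $f_\theta$ is bounded. So~\eqref{eq:transport} holds for all $b\in C_0^\infty(\mathcal Z)$, and therefore $f_\theta=q^2\circ\mathcal T_{-\theta}$ on $\mathcal Z$. This proves the claim.

If $\supp q$ is disjoint from its image under $\mathcal T_{2\pi m}$, choose a real $b$ equal to one near $\supp q$ and vanishing on that image. Then $\|\Op(b)V^mQ\|_2^2=o(k)$ by the claim, and by the Cauchy--Schwarz inequality
\begin{equation}\label{eq:noreturn}
\Tr(Q^*V^mQ)=o(k)\,.
\end{equation}

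Fix $\eta>0$. Choose a continuous function $g$ on the unit circle with $0\leq g(e^{-i\phi})\leq\phi$ for $\phi\in[0,2\pi)$ and with mean at least $\pi-\eta$. Approximate it uniformly within $\eta$ by a trigonometric polynomial of degree $M$. Since the fixed points form a null set, there are finitely many symbols $q_i$ as above such that $\sum_iq_i^2\leq1$, $\frac1{2\pi}\sum_i\int q_i^2\geq1-\eta$, and~\eqref{eq:noreturn} holds for each $q_i$ and all $1\leq|m|\leq M$. As $g(V)\geq0$ and $\sum_iQ_iQ_i^*\leq1+o(1)$,
\begin{equation*}
\sum_j\phi_j\geq\Tr g(V)\geq(1-o(1))\sum_i\Tr\bigl(Q_i^*g(V)Q_i\bigr)\geq k\bigl(\pi-C\eta-o(1)\bigr)\,.
\end{equation*}
This proves~\eqref{eq:goal} and hence the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:min}]
Apply Theorem~\ref{thm:main} with the value of $\lambda$ for which its lower bound equals $n$. This gives a Jordan domain of unit area with
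\begin{equation*}
\lambda_n(\Omega)\leq4\pi n+(4\pi-3c_0)\sqrt n
\end{equation*}
for some $c_0>0$ and all large $n$. By~\eqref{eq:disc} the first assertion holds for every $c\leq c_0$.

Suppose that the second assertion fails for every $c\leq c_0$. Then along some sequence $n\to\infty$ there are Jordan domains $\Omega_n$ of unit area with $\Haus^1(\partial\Omega_n)\to2\sqrt\pi$ and $\lambda_n(\Omega_n)\leq4\pi n+(4\pi-2c_0)\sqrt n$. Theorem~\ref{thm:rigid} with $\Lambda=\lambda_n(\Omega_n)+1$ gives $\lambda_n(\Omega_n)\geq4\pi n+4\pi\sqrt n-o(\sqrt n)$, a contradiction.

Finally, sets converging to a disc in $C^1$ are eventually Jordan domains, and their perimeters converge to that of the disc.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} P.~R.~S. Antunes and P. Freitas, \emph{Optimal spectral rectangles and lattice ellipses}, Proc. R. Soc. A \textbf{469} (2013), 20120492.

\bibitem{Ba} M. Baur, \emph{Exact Weyl formula for rectifiable Jordan domains}, arXiv:2612.01944.

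\bibitem{Bu} D. Bucur, \emph{Minimization of the $k$-th eigenvalue of the Dirichlet Laplacian}, Arch. Ration. Mech. Anal. \textbf{206} (2012), 1073--1083.

\bibitem{BF} D. Bucur and P. Freitas, \emph{Asymptotic behaviour of optimal spectral planar domains with fixed perimeter}, J. Math. Phys. \textbf{54} (2013), 053504.

\bibitem{CE} B. Colbois and A. El Soufi, \emph{Extremal eigenvalues of the Laplacian on Euclidean domains and closed surfaces}, Math. Z. \textbf{278} (2014), 529--546.

\bibitem{EPT} S. Eswarathasan, I. Polterovich and J.~A. Toth, \emph{Smooth billiards with a large Weyl remainder}, arXiv:1304.6440.

\bibitem{Fe} W. Feller, \emph{An introduction to probability theory and its applications}, Vol.~II, 2nd ed., Wiley, 1971.

\bibitem{FL1} R.~L. Frank and S. Larson, \emph{On the error in the two-term Weyl formula for the Dirichlet Laplacian}, J. Math. Phys. \textbf{61} (2020), 043504.

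\bibitem{FL2} R.~L. Frank and S. Larson, \emph{Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains}, Invent. Math. (2025), arXiv:2407.11808.

\bibitem{FL3} R.~L. Frank and S. Larson, \emph{Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains}, arXiv:2410.04769.

\bibitem{GL} P. G\'erard and \'E. Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. \textbf{71} (1993), 559--607.

\bibitem{Ha} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, Ann. of Math. \textbf{171} (2010), 605--618.

\bibitem{Iv} V. Ivrii, \emph{Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary}, Funct. Anal. Appl. \textbf{14} (1980), 98--106.

\bibitem{KF} N.~V. Kuznetsov and B.~V. Fedosov, \emph{An asymptotic formula for eigenvalues of a circular membrane}, Differ. Uravn. \textbf{1} (1965), 1682--1685.

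\bibitem{LT} V.~F. Lazutkin and D.~Ya. Terman, \emph{Estimation of the remainder in the Weyl formula}, Funct. Anal. Appl. \textbf{15} (1982).

\bibitem{MP} D. Mazzoleni and A. Pratelli, \emph{Existence of minimizers for spectral problems}, J. Math. Pures Appl. \textbf{100} (2013), 433--453.

\bibitem{Ra} J. Ralston, \emph{Gaussian beams and the propagation of singularities}, in: Studies in partial differential equations, MAA Stud. Math. \textbf{23} (1982), 206--248.

\bibitem{SV} Yu. Safarov and D. Vassiliev, \emph{The asymptotic distribution of eigenvalues of partial differential operators}, Amer. Math. Soc., 1997.

\bibitem{Se} R. Seeley, \emph{A sharp asymptotic remainder estimate for the eigenvalues of the Laplacian in a domain of $\R^3$}, Adv. Math. \textbf{29} (1978), 244--269.

\bibitem{SW} B. Simon and T. Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. \textbf{39} (1986), 75--90.

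\bibitem{TW} Q. Tang and Z. Wang, \emph{Strict Dirichlet P\'olya inequality for simply connected planar domains}, arXiv:2610.13139.

\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
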